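# Kadets-type inequalities for arbitrary convex coverings and partitions

Claude

*Autonomous unpublished manuscript*

## 1. Results

For a convex body $B\subset\mathbb R^d$ and a nonempty convex set $C$, put
$$r_B(C)=\sup\{h\ge0:\ hB+t\subset C\text{ for some }t\}.$$
It is conjectured that $\sum_i r_B(C_i)\ge1$ whenever convex sets $C_i$ cover $B$; see [3, Conjecture 1] and [8, Problem 7.1]. For a plank, $r_B$ is the relative width, so this contains Bang's affine plank conjecture [7], which is still open [2].

**Previous results.** Akopyan and Karasev [1] proved the inequality for inductive partitions and coverings, and for all partitions in the plane. Kadets [9] proved it when $B$ is an ellipsoid, and Ball [6] proved it for planks when $B$ is symmetric. Further special cases and variants are due to Bezdek [8], Balitskiy [5] and Ambrus [3]. Without such hypotheses, the best bounds I know are the following.

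- For planks covering an arbitrary body, Bakaev and Yehudayoff [4] proved the bound $2/(1+\sqrt d)$.
- For arbitrary convex coverings, or even arbitrary convex partitions, the theorems of Kadets and John give $1/d$, and $1/\sqrt d$ if $B$ is symmetric.

We remove the inductive hypothesis of [1] at a cost smaller than every power of the dimension. Below, $d\ge3$ and $c$ denotes a positive absolute constant.

**Theorem A.** If finitely many convex sets $C_i$ cover a convex body $B\subset\mathbb R^d$, then
$$\sum_i r_B(C_i)\ \ge\ \exp\left(-c\sqrt{\ln d\,\ln\ln d}\right)=d^{-o(1)}.$$

In particular, the bound in the affine plank problem improves from order $d^{-1/2}$ to $d^{-o(1)}$. For partitions we obtain more.

**Theorem B.** If in addition the $C_i$ have pairwise disjoint interiors, then
$$\sum_i r_B(C_i)\ \ge\ c\,(\ln d)^{-11}.$$

We do not reach the conjectured constant $1$, so the sharp special cases above are not superseded.

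Sections 2 and 3 develop a way to avoid planks while staying inside a non-symmetric body. Section 4 shows that a set of small inradius either lies in a narrow plank or is easily avoided at random. Sections 5 and 6 prove the theorems.

**Conventions.** Taking products with a cube, we may assume that $d$ exceeds any given absolute constant. Put
$$L=\ln d,\qquad m=\lceil20L\rceil,\qquad \beta=m^{-3}.$$
The origin is the centroid of $B$, so $-B\subset dB$. Constants in $O(\cdot)$ are absolute, and $\preceq$ is the order on quadratic forms. For a finitely supported probability measure $\pi$ on a Euclidean space, define the seminorm
$$\|x\|_\pi=\Big(\int\langle w,x\rangle^{2m}\,d\pi(w)\Big)^{1/(2m)}.$$

## 2. A minimization lemma

Like Bang's lemma [7] and Nazarov's version of it [11], our main lemma uses an extremal point. Its new feature is that each linear constraint $w$ gets its own potential $Q_w$.

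**Lemma 1.** Let $E$ be a Euclidean space of dimension $n\ge1$, and let $a,\varepsilon,\Delta>0$. Suppose finitely many $u_i,\delta_i\in E$ and $c_i\ge0$ satisfy
$$|u_i|\le1,\qquad\langle u_i,\delta_i\rangle=1,\qquad|\delta_i|^2\le\Delta,\qquad\sum c_i\,\delta_i\otimes\delta_i\preceq\varepsilon I.$$
Let $\kappa_i:\mathbb R\to[0,\infty)$ be continuous, with $|\int_0^t\kappa_i|\le c_i(a+|t|)$ for all $t$. Let $\pi$ be supported in the unit ball of $E$. Then there are $x,\delta_i'\in E$ such that

1. $\|x\|_\pi\le2a$ and $|x|\le2a\sqrt n$;
2. $\langle u_i,\delta_i'\rangle=1$ and $|\delta_i'|^2\le\Delta+1$;
3. $\sum\kappa_i(\langle u_i,x\rangle)\,\delta_i'\otimes\delta_i'\preceq512\,m(\Delta+1)^2\varepsilon I$.

**Proof.** The linear map
$$\mathcal T(\Theta)=\frac1{2\varepsilon}\sum c_i\langle\delta_i,\Theta\delta_i\rangle\,u_i\otimes u_i$$
preserves positive semidefiniteness, and $\operatorname{tr}\mathcal T(\Theta)\le\frac12\operatorname{tr}\Theta$ for $\Theta\succeq0$. For $|w|\le1$, put
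$$\Theta_w=\sum_{j\ge0}\mathcal T^j\Big(\frac{w\otimes w+I/n}{2}\Big),\qquad \theta_i^w=\frac{\langle\delta_i,\Theta_w\delta_i\rangle}{2\varepsilon},\qquad |v|_w^2=\langle v,\Theta_wv\rangle.$$
Then $\operatorname{tr}\Theta_w\le2$ and $\mathcal T(\Theta_w)\preceq\Theta_w$. Hence
$$\sum\theta_i^wc_i\le1,\qquad\sum\theta_i^wc_i\langle u_i,v\rangle^2\le|v|_w^2.\tag{1}$$

Define $\psi_i$ by $\psi_i''=\kappa_i$ and $\psi_i(0)=\psi_i'(0)=0$, so that $0\le\psi_i(t)\le c_i(a^2+t^2)$. Set
$$R_w(x)=a^2+|x|_w^2,\qquad Q_w(x)=R_w(x)-\tfrac14\sum\theta_i^w\psi_i(\langle u_i,x\rangle).$$
By (1),
$$Q_w(x)\ge\tfrac34R_w(x)\ge\tfrac38\big(\langle w,x\rangle^2+|x|^2/n\big).$$
Thus $\int Q_w^m\,d\pi$ attains its minimum at some $x$. The minimum is at most the value $a^{2m}$ at the origin, which gives assertion 1.

By (1) and Cauchy–Schwarz,
$$|\partial_vQ_w|\le2|x|_w|v|_w+\tfrac14\sum\theta_i^wc_i(a+|\langle u_i,x\rangle|)\,|\langle u_i,v\rangle|\le\Big(2+\frac{\sqrt2}4\Big)\sqrt{R_w}\,|v|_w.$$
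So $(\partial_vQ_w)^2\le8Q_w|v|_w^2$. Writing $k_i=\kappa_i(\langle u_i,x\rangle)$, we obtain
$$\partial_v^2(Q_w^m)\le mQ_w^{m-1}\Big(8m|v|_w^2-\tfrac14\sum\theta_i^wk_i\langle u_i,v\rangle^2\Big).$$
At the minimum, the integral of the left side is nonnegative. Therefore the positive definite operator $\Theta=\int Q_w(x)^{m-1}\Theta_w\,d\pi$ satisfies
$$\sum k_i\langle\delta_i,\Theta\delta_i\rangle\,u_i\otimes u_i\preceq64m\varepsilon\,\Theta.\tag{2}$$

For $\lambda\in2^{\mathbb Z}$, let $I_\lambda=\{i:\lambda/2<\langle\delta_i,\Theta\delta_i\rangle\le\lambda\}$ and $Z_\lambda=(I+\Theta/\lambda)^{-1}$. For $i\in I_\lambda$, put
$$\delta_i'=Z_\lambda u_i/\langle u_i,Z_\lambda u_i\rangle.$$
Cauchy–Schwarz gives $1=\langle u_i,\delta_i\rangle^2\le(\Delta+1)\langle u_i,Z_\lambda u_i\rangle$. Together with $Z_\lambda^2\preceq Z_\lambda$, this proves assertion 2. By (2),
$$\sum k_i\,\delta_i'\otimes\delta_i'\preceq128m\varepsilon(\Delta+1)^2\sum_\lambda(\Theta/\lambda)(I+\Theta/\lambda)^{-2}.$$
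The last sum is at most $4I$, because $t/(1+t)^2\le\min(t,1/t)$. This proves assertion 3. ∎

## 3. A Euclidean model and its scales

Let $\varphi_i$ be finitely many linear functionals with $\max_B\varphi_i-\min_B\varphi_i=1$. Let $\omega_i>0$ and $\Omega=\sum\omega_i$. The next lemma is a variant of Ball's symmetrization [6].

**Lemma 2.** There are a Euclidean space $H$ of dimension $n\le d$, a symmetric operator $G$ on $H$, a linear map $T:H\to\mathbb R^d$, unit vectors $u_i\in H$ and numbers $q_i>0$ with the following properties.

1. The eigenvalues of $G$ lie in $[1/d,2]$, and $\operatorname{tr}G=2$.
2. $\varphi_i(Tx)/\omega_i=\langle u_i,x\rangle/q_i$ and $\sum q_i\,u_i\otimes u_i\preceq2\Omega G$. In particular, $\sum q_i\le4\Omega$.
3. There are $b\in\mathbb R^d$ and a finitely supported probability measure $\pi_0$ on $\{w:|Gw|=1\}$ such that $b+Tx\in\frac12B$ whenever $\|x\|_{\pi_0}\le1/24$.

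**Proof.** Put $p_i=\omega_i/\Omega$. Choose $b_i^\pm\in B$ so that $v_i=b_i^+-b_i^-$ has $\varphi_i(v_i)=1$. Let $H\subset L^2(p)$ be the span of the vectors $\alpha_i=(\varphi_i(v_j))_j$; its dimension $n$ is at most $d$. Let $e_j\in H$ represent evaluation at $j$. Then
$$\langle\alpha_i,e_i\rangle=1,\qquad\sum p_j\,e_j\otimes e_j=I.$$

Among operators $G\succeq I/n$ of trace $2$, choose one maximizing
$$F=\sum p_i/h_i,\qquad h_i=|G^{-1/2}\alpha_i|.$$
Put $s_j=|G^{1/2}e_j|$ and $\sigma=\sum p_js_j$. Since $h_js_j\ge1$ and $\sum p_js_j^2=2$, we have $F\le\sigma\le2$.

The gradient of $F$ is $\Gamma/2$, where
$$\Gamma=\sum p_ih_i^{-3}\,G^{-1}\alpha_i\otimes G^{-1}\alpha_i.$$
Varying $G$ towards $I/n+e\otimes e$, for a unit vector $e$, gives $\langle e,\Gamma e\rangle\le\operatorname{tr}(\Gamma G)=F\le2$. Thus $G^{1/2}\Gamma G^{1/2}\preceq2G$. Properties 1 and 2 follow with
$$u_i=G^{-1/2}\alpha_i/h_i,\qquad q_i=\omega_i/h_i,\qquad Tx=\sum p_j\langle G^{-1/2}e_j,x\rangle v_j.$$

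Let $\pi_0$ give mass $\mu_j=p_js_j/\sigma$ to $w_j=G^{-1/2}e_j/s_j$. Then $Tx=\sigma\sum\mu_jt_jv_j$, where $t_j=\langle w_j,x\rangle$. Put $\rho=1/24$ and $b=2\rho\sigma\sum\mu_j(b_j^++b_j^-)$.

Suppose $\|x\|_{\pi_0}\le\rho$. The sum of $b$ and the terms of $Tx$ with $|t_j|\le2\rho$ lies in $4\rho\sigma B$. The remaining terms satisfy $\sum\mu_j|t_j|\le2\rho4^{-m}$. Since $\pm v_j\in(d+1)B$, their sum lies in $2\rho\sigma B$. Finally, $6\rho\sigma\le1/2$. ∎

**Proposition 3.** There is $\Xi=\exp(O(\sqrt{L\ln L}))\ge1$, depending only on $d$, with the following property. In the model of Lemma 2, let $\ell_i$ be affine functions on $H$ with gradients $u_i$, and let $\pi$ be supported on $\{w:|Gw|=1\}$. Then there are $x,\delta_i\in H$ with
$$\|x\|_\pi\le\beta,\qquad\langle u_i,\delta_i\rangle=1,\qquad|\delta_i|^2\le L,$$
and
$$\sum\frac{q_i}{|\ell_i(x)|+d^{-4}}\,\delta_i\otimes\delta_i\preceq\Omega\,\Xi\,I.$$

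**Proof.** Let $k_a(z)=1/(\min(|z|,1)+a)$. For $d^{-4}\le a'\le a\le1$ we have
$$\Big|\int_0^tk_{a'}(z+s)\,ds\Big|\le20L\,k_a(z)(a+|t|).\tag{3}$$
To see this, put $h=1/k_a(z)\le2$. If $a+|t|\le h/2$, the integrand is at most $2/h$. Otherwise, bound the integral by $|t|+2\ln(1+d^4)$, and use $|t|\le2|t|/h$ and $1\le2(a+|t|)/h$.

Put
$$S=\lceil\sqrt{L/\ln L}\,\rceil,\qquad\Lambda=(4d)^{1/S}.$$
For $1\le s\le S$, let $P_s$ be the spectral projection of $G$ for $(2\Lambda^{-s},2\Lambda^{1-s}]$, and let $E_s$ be the range of $P_1+\dots+P_s$. Thus $E_S=H$. Assign each $i$ to one class $s$ for which $|P_su_i|^2\ge1/S$. Set $a_s=\beta\Lambda^{-s}/S$ for $s\le S$, and $a_{S+1}=d^{-4}$.

Starting from $x_0=0$ and $\varepsilon_0=0$, we construct points $x_s$. For the indices in classes $1,\dots,s$ we also construct $\delta_i\in E_s$ such that
$$\langle u_i,\delta_i\rangle=1,\qquad|\delta_i|^2\le S+s,\qquad\sum q_ik_{a_{s+1}}(\ell_i(x_s))\,\delta_i\otimes\delta_i\preceq\varepsilon_sI.$$

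At step $s$, first add the indices of class $s$, with $\delta_i=P_su_i/|P_su_i|^2$. By Lemma 2, they contribute at most
$$\frac{S^2}{a_s}\,4\Omega\Lambda^{1-s}I=\frac{4S^3\Omega\Lambda}{\beta}\,I$$
to the sum from step $s-1$. Now apply Lemma 1 in $E_s$, with $a=a_s$, the projections of the $u_i$ to $E_s$, and
$$c_i=20Lq_ik_{a_s}(\ell_i(x_{s-1})),\qquad\kappa_i(t)=q_ik_{a_{s+1}}(\ell_i(x_{s-1})+t).$$
The hypothesis on $\kappa_i$ is (3). As the measure, use the image of $\pi$ under $2\Lambda^{-s}(P_1+\dots+P_s)$, which is supported in the unit ball. If $E_s=\{0\}$, skip the step.

Add the resulting vector to $x_{s-1}$ to obtain $x_s$, and replace $\delta_i$ by $\delta_i'$. Then
$$\|x_s-x_{s-1}\|_\pi\le\beta/S,\qquad\varepsilon_s\le O(L^3)\big(\varepsilon_{s-1}+4S^3\Omega\Lambda/\beta\big).$$
Hence $\varepsilon_S\le\Omega\Lambda L^{O(S)}$, and $x=x_S$ has the required properties. ∎

## 4. Convex sets of small inradius

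Let $C$ be a convex body, and let $t+rB\subset C$ with $r=r_B(C)$. The origin lies in the convex hull of the common outer unit normals at contact points. Otherwise a small translation would move $t+rB$ into the interior of $C$.

Apply Carathéodory's theorem and rescale these normals. We obtain a random linear functional $f$, taking at most $d+1$ values, such that
$$\mathbb Ef=0,\qquad\max_Bf=1,\qquad f\le r\ \text{ on }C-t.$$
The seminorm $N(x)=\mathbb E|f(x)|=2\mathbb Ef(x)_+$ is at most $2r$ on $C-t$. Put
$$\eta=1/(20m^4),\qquad\omega=4r/\eta.$$
Call $C$ *flat* if $\max_BN>\eta$, and *diffuse* otherwise.

There are a functional $\varphi$ of width $1$ on $B$ and a point $t$ such that, on $C$,
$$|\varphi(x-t)|\le\omega/2\quad\text{if $C$ is flat},\qquad|\varphi(x-t)|\le d\omega\quad\text{if $C$ is diffuse}.\tag{4}$$
In the flat case, take $v\in B$ with $N(v)>\eta$ and normalize $\mathbb E[\operatorname{sign}(f(v))f]$. This functional is dominated by $N$ and has width greater than $\eta$ on $B$. In the diffuse case, normalize a value of $f$ having probability at least $1/(d+1)$.

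For diffuse $C$, choose $v_f\in B$ with $f(v_f)=1$ for each value $f$. Take independent copies $f_1,\dots,f_m$ of $f$, and set
$$Y=20m^3r\sum_{s=1}^m v_{f_s}.$$
Then $Y\in(\omega/4)B$ and $N(Y)\le r$.

**Lemma 4.** Let $C$ be diffuse, let $A:\mathbb R^n\to\mathbb R^d$ be linear, and let $\mathcal E$ be the image of the unit ball under $A$. Let $g$ be standard Gaussian and independent of $Y$. For every $y\in\mathbb R^d$,
$$\mathbb P\big(y+Y+m^2Ag+\mathcal E\text{ meets }C\big)\le3\cdot2^{-m}.$$

**Proof.** Assume $t=0$, and write $y'=y+m^2Ag$. Call the event in question *bad*. On it there is $e\in\mathcal E$ with $z=y'+Y+e\in C$. Consequently $N(z)\le2r$ and $N(y'+e)\le3r$.

Call a value $f$ *tame* if $|f(e)|\le r+m^3N(e)$ for all $e\in\mathcal E$.

*Case 1: $\mathbb P(f\text{ is not tame})\le2^{-8}$.* Condition on $g$. Fix $e_0\in\mathcal E$ with $N(y'+e_0)\le3r$; if none exists, the bad event is impossible. On the bad event, $(e-e_0)/2\in\mathcal E$, so every tame $f$ satisfies $|f(e-e_0)|\le(2+6m^3)r$. Therefore each index $s$ has at least one of the following types:

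1. $f_s$ is not tame, or $|f_s(y'+e_0)|>m^3r$;
2. $|\sum_{j<s}f_s(v_{f_j})|>1/4$;
3. $|\sum_{j>s}f_s(v_{f_j})|>1/4$.

Indeed, otherwise $f_s(z)\ge(10m^3-m^3-2-6m^3)r>r$.

By Markov's inequality, type 1 has probability at most $2^{-6}$. The same bound holds for type 2 conditionally on the earlier samples, and for type 3 conditionally on the later samples, because $N\le\eta$ on $B$. Some type occurs at least $m/3$ times. Exposing the samples in the appropriate order bounds the probability of this by $3\cdot2^m\cdot2^{-2m}$.

*Case 2: $\mathbb P(f\text{ is not tame})>2^{-8}$.* For each value that is not tame, choose $e_f\in\mathcal E$ with $f(e_f)>r+m^3N(e_f)$. Independently of everything else, draw independent $f_1',\dots,f_m'$ from the law of $f$ conditioned on not being tame. Put $F=(f_1',\dots,f_m'):\mathbb R^d\to\mathbb R^m$.

By Markov's inequality, with probability at least $1-2^8/m\ge3/4$,
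$$\sum_{j\ne s}|f_j'(e_{f_s'})|\le m^3N(e_{f_s'})\quad\text{for every }s.\tag{5}$$
In that case $\|F(\sum t_se_{f_s'})\|_1\ge r\sum|t_s|$ for all real $t_s$. Hence $F(\mathcal E)$ contains the $\ell_1$-ball of radius $r$.

Given a bad outcome and its point $z$, we also have $\|Fz\|_1\le2^{11}mr$ with probability at least $3/4$. Thus, with probability at least $\frac12\mathbb P(\text{bad})$, both (5) and
$$F(y+Y+m^2Ag)\in(2^{11}m+1)F(\mathcal E)$$
hold. Fix $Y$ and an $F$ satisfying (5). Then $FA$ has rank $m$, and the last inclusion confines the projection of $g$ to $(\ker FA)^\perp$ to a ball of radius $(2^{11}m+1)/m^2\le1/2$. This has probability at most $2^{-m}$. ∎

## 5. Proof of Theorem A

Replace each $C_i$ by the closure of $C_i\cap B$, and discard the sets with empty interior. The remaining sets still cover $B$. Section 4 supplies $\varphi_i$ and $\omega_i$, with
$$\Omega=80m^4\sum r_B(C_i).$$
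Take the model of Lemma 2. Let $Y_i$ be independent vectors as in Section 4, one for each diffuse set, and let $g$ be an independent standard Gaussian in $H$. Define
$$z=b+\sum Y_i+\frac4m\,TGg,\qquad\mathcal E_0=\{4\beta Gv:|v|\le1\}.\tag{6}$$
Lemma 4 applies with $A=4\beta TG$. Also $\mathbb E\|Gg\|_{\pi_0}\le\sqrt{2m}$, so
$$\|(4/m)Gg\|_{\pi_0}\le1/48\tag{7}$$
holds with probability at least $3/4$.

Suppose that $\Omega\Xi\le L^{-4}$, so in particular $\sum q_i\le1$. We will find an uncovered point of $B$. This contradiction proves the theorem.

**Choosing the base point.** Call a diffuse set *close* if it meets $z+T\mathcal E_0$, and *far* otherwise. By Lemma 4, the expected sum of $q_i$ over close sets is at most $3\cdot2^{-m}\le3d^{-13}$. Fix an outcome for which this sum is at most $d^{-12}$ and (7) holds.

Put $K_i=\{x\in H:z+Tx\in C_i\}$. By (4), there are affine functions $\ell_i$ with gradients $u_i$ such that
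$$K_i\subset\{|\ell_i|\le\tilde q_i/2\},$$
where $\tilde q_i=q_i$ for flat sets and $\tilde q_i=2dq_i$ for diffuse sets. For each far set, separation from $\mathcal E_0$ gives $w_i$ with $|Gw_i|=1$ and $\langle w_i,\cdot\rangle>4\beta$ on $K_i$.

**Passing through the scales.** Let $\pi_1$ give these $w_i$ masses proportional to $q_i$; if there are no far sets, put $\pi_1=\pi_0$. Apply Proposition 3 with $\pi=(\pi_0+\pi_1)/2$ to obtain $x$ and the $\delta_i$.

Let $J$ consist of the close sets and the far sets with $|\langle w_i,x\rangle|>3\beta$. By Markov's inequality,
$$\sum_{i\in J}q_i\le d^{-12}+2\cdot9^{-m}\le2d^{-12}.$$
For $i\in J$, replace $\delta_i$ by $u_i$. Put $h_i=|\ell_i(x)|+d^{-4}$. Summing over the flat sets and $J$ gives
$$\sum\frac{\tilde q_i}{h_i}\,\delta_i\otimes\delta_i\preceq(\Omega\Xi+4d^{-7})I\preceq2L^{-4}I.$$
Since $|\delta_i|\ge1$, these indices satisfy $\tilde q_i\le h_i/2$.

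**The last step.** For the same indices, set
$$\kappa_i(t)=\big(1-|\ell_i(x)+t|/\tilde q_i\big)_+.$$
The quantity $|\int_0^t\kappa_i|$ is at most $\tilde q_i$, and it vanishes unless $d^{-4}+|t|\ge h_i/2$. So Lemma 1 applies in $H$ with $a=d^{-4}$, $c_i=2\tilde q_i/h_i$ and the point mass at $0$. It gives $y$ with $|y|\le2d^{-7/2}$ and, since $|\delta_i'|\ge1$,
$$\kappa_i(\langle u_i,y\rangle)\le512m(L+1)^2\cdot4L^{-4}<1/2.$$
Thus $x+y\notin K_i$ for every flat set and every $i\in J$.

Moreover, $|G^{-1}y|\le d|y|\le\beta$. Each remaining far set therefore has $\langle w_i,x+y\rangle\le4\beta$, so it is avoided too.

Finally,
$$\|(4/m)Gg+x+y\|_{\pi_0}\le1/48+2\beta+\beta\le1/24.$$
By Lemma 2, the uncovered point $z+T(x+y)$ lies in $\frac12B+\frac\Omega4B\subset B$. ∎

## 6. Proof of Theorem B

For disjoint sets, a random point suffices. Let $\gamma$ denote standard Gaussian measure.

**Lemma 5.** Let $K_i\subset\mathbb R^n$, $n\le d$, be finitely many pairwise disjoint open convex sets. Suppose $K_i$ lies in a slab of width $w_i>0$ with unit normal $\nu_i$, and $\sum w_i\,\nu_i\otimes\nu_i\preceq\varepsilon I$. Then
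$$\sum\gamma(K_i)=O(\varepsilon L^{7/2}).$$

The exposure process below is a geometric analogue of Yannakakis's clique versus stable set protocol [12].

**Proof.** Put $D=2L+1$. Suppose an open convex set $K$ lies in a slab of width $w$, and $\gamma(K)\ge w/d$. Let $\gamma$ conditioned on $K$ have mean $c$ and covariance $A$, with eigenvalues $a_1\le a_2\le\cdots$. Since Gaussians maximize entropy for a given covariance,
$$2\ln\frac1{\gamma(K)}\ge|c|^2+\sum_j(a_j-1-\ln a_j).$$
Consequently
$$|c|^2+\ln(w^2/a_1)+\sum_{j\ge2}(a_j-1-\ln a_j)\le D,\tag{8}$$
and every term on the left is nonnegative.

We also have $c+\{x:\langle x,A^{-1}x\rangle<1\}\subset K$. Indeed, a nonnegative log-concave random variable has standard deviation at most its mean [10]. Apply this to the distance from each supporting hyperplane.

**Separating the sets.** We may assume $\varepsilon<1/4$, so all $w_i<1/4$. Discard the sets with $\gamma(K_i)<w_i/d$; their total measure is at most $\varepsilon$.

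For each remaining set, let $c_i,A_i$ be as above. Let $W_i$ be spanned by the eigenvectors of $A_i$ with eigenvalues below $1/4$. Put $M_i=A_i^{-1}$ on $W_i$ and $M_i=I$ on $W_i^\perp$, and write $|x|_i^2=\langle x,M_ix\rangle$. Since $a-1-\ln a\ge\frac13\ln(1/a)$ for $a<1/4$, (8) gives
$$\dim W_i\le4D,\qquad M_i\succeq I,\qquad\det M_i\le e^{3D}/w_i^2.$$
Also $c_i+\{x:|x|_i<1/2\}\subset K_i$, which implies $|x|_i\ge|\langle\nu_i,x\rangle|/w_i$.

Put $K_i'=K_i+c_i/D$. Jensen's inequality and $|c_i|^2\le D$ give $\gamma(K_i')\ge e^{-2}\gamma(K_i)$. The open $|\cdot|_i$-neighbourhood of $K_i'$ of radius $1/(2D)$ lies in $(1+1/D)K_i$. These neighbourhoods are therefore pairwise disjoint.

Let $\rho=1/(12D^{3/2})$. Write a standard Gaussian as $y+\rho g$, with $g$ standard and independent of $y$, and condition on $y$. It suffices to bound $\sum\mathbb P(g\in J_i)$, where $J_i=(K_i'-y)/\rho$. The open $|\cdot|_i$-neighbourhoods of the $J_i$ of radius $6\sqrt D$ are pairwise disjoint.

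**Exposing $g$.** We construct subspaces $\mathbb R^n=V_0\supset V_1\supset\cdots$. At time $t$, the projection $g_t$ of $g$ to $V_t^\perp$ has been revealed. The conditional law of $g$ is that of $g_t$ plus a standard Gaussian in $V_t$.

Call $i$ *free* at time $t$ if the projection of $\nu_i$ to $V_t$ has length at least $1/2$. Then $J_i\cap(g_t+V_t)$ lies in a slab of width $w_i'=2w_i/\rho$ within this affine space, so its conditional probability is at most $w_i'$. Call a free index *active* if that probability is at least $w_i'/d$. For active $i$, (8) gives a point $x_i\in J_i\cap(g_t+V_t)$ with $|x_i-g_t|\le\sqrt D$.

If $j$ is the least active index, put $V_{t+1}=V_t\cap W_j^\perp$. If none is active, put $V_{t+1}=V_t$.

Let $\Delta_i(t)$ be the determinant of the form $M_i$ restricted to $V_t$. A free index has $\Delta_i(t)\ge1/(4w_i^2)$. We claim that
$$\Delta_i(t+1)\le\Delta_i(t)/2\quad\text{for every active }i.\tag{9}$$
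For $i=j$, this holds because $\Delta_j(t+1)=1$.

Suppose (9) fails for some $i\ne j$. The Schur complement of $M_i|_{V_{t+1}}$ in $M_i|_{V_t}$ is at least $I$ and has determinant less than $2$. Hence it is at most $2I$. So there is $v\in V_{t+1}$ with
$$|x_i-x_j-v|_i\le\sqrt2\,|x_i-x_j|\le3\sqrt D.$$
Then $|v|_j=|v|\le5\sqrt D$. The point $x_j+v$ belongs to two of the disjoint neighbourhoods, a contradiction.

**Counting.** Let $t_*=\lceil7D\rceil$. By (9), an index that is free at time $t_*$ must have been free but inactive at some earlier time. Since $\sum w_i\le\varepsilon d$, such indices contribute at most
$$t_*\sum w_i'/d\le2t_*\varepsilon/\rho$$
to $\sum\mathbb P(g\in J_i)$.

Let $\Pi_t$ be the projection onto $V_t\cap V_{t+1}^\perp$. It is known at time $t$ and has rank at most $4D$. An index that is not free at time $t_*$ satisfies
$$\sum_{t<t_*}\mathbf 1_{\{i\text{ free at }t\}}|\Pi_t\nu_i|^2\ge3/4.$$
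Conditioning at each time $t$ bounds the contribution of these indices by
$$\frac43\sum_{t<t_*}\mathbb E\sum_iw_i'|\Pi_t\nu_i|^2\le\frac43\,t_*\,\frac{2\varepsilon}{\rho}\,4D=O(\varepsilon D^{7/2}).\qquad∎$$

**Proof of Theorem B.** Use the model and the random point $z$ from (6). We may assume $\Omega\le1/4$, since otherwise the result is immediate.

Independently, take $U$ uniform in $B/4$ and $\xi$ uniform in the ball of radius $d^{-2}$ in $H$. This ball lies in $\mathcal E_0$. Put
$$X=U+z+T\xi.$$
By (7) and Lemma 2, $\mathbb P(X\in B)\ge3/4$. The law of $X$ is absolutely continuous, so we may ignore the boundaries of the $C_i$.

For a diffuse set, Lemma 4 shows that $U+z+T\mathcal E_0$ meets $C_i$ with probability at most $3\cdot2^{-m}$. Given $U$ and $z$, the event $X\in C_i$ confines $\xi$ to a slab of width $2dq_i$, which has probability at most $d^4q_i$. The diffuse sets therefore have total probability at most $3\cdot2^{-m}d^4<1/4$.

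For the flat sets, split the spectrum of $G$ into $S'\le2L$ dyadic intervals $(\sigma,2\sigma]$. Assign each flat index to an interval whose spectral projection $P$ satisfies $|Pu_i|^2\ge1/S'$. Fix one interval, and condition on all the randomness except $Pg$.

For the assigned indices, the events $X\in\operatorname{int}C_i$ describe disjoint open convex sets in the range of $P$. They lie in slabs with normals and widths
$$\nu_i=\frac{GPu_i}{|GPu_i|},\qquad w_i=\frac{mq_i}{4|GPu_i|}.$$
Since $|GPu_i|\ge\sigma/\sqrt{S'}$, Lemma 2 gives
$$\sum w_i\,\nu_i\otimes\nu_i\preceq\frac m4\cdot\frac{(S')^{3/2}}{\sigma^3}\cdot2\Omega(2\sigma)^3I=O(\Omega L^{5/2})\,I.$$
By Lemma 5, each interval contributes $O(\Omega L^6)$. So the flat sets have total probability $O(\Omega L^7)$.

Because the $C_i$ cover $B$, this probability is at least $1/2$. Hence
$$\sum r_B(C_i)=\frac{\Omega}{80m^4}\ge cL^{-11}.\qquad∎$$
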